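\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,microtype}

\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbf K}
\newcommand{\hh}{\mathbf h}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\VE}{\varepsilon}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Simplices of Codimension Two in Dense Subsets of $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Magyar showed that a subset of $\Z^d$ of positive upper Banach density contains all large, suitably divisible dilates of a given $k$-simplex if $d\geq 2k+5$. Lyall, Magyar, Newman and Woolfitt lowered this to $d\geq 2k+3$. We let the shape of the simplex vary and find the optimal dimensions. Dense subsets of $\Z^{k+2}$ contain a fixed dilate of every large lattice $k$-simplex that is not too thin and has nearly squarefree determinant. Dense subsets of $\Z^d$ contain every $k$-simplex with large altitudes and suitably divisible squared edge lengths if and only if $d\geq k+4$. Both results come from a multiple recurrence theorem that needs information on only one coordinate of the vertices.
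\end{abstract}
\maketitle
\setlength{\parskip}{4pt}

\section{Introduction}

\subsection{Simplices in dense sets and existing results}

Furstenberg, Katznelson and Weiss \cite{FKW} proved that planar sets of positive upper density determine all large distances. Bourgain \cite{B} extended this to the large dilates of a $k$-simplex in $\R^d$, for $d\geq k+1$.

In the lattice we measure size by the upper Banach density
\[\delta^*(A)=\lim_{N\to\infty}\ \sup_{x\in\Z^d}N^{-d}\,|A\cap(x+\{1,\dots,N\}^d)|.\]
If $d\geq5$ and $\delta^*(A)>0$, then by a theorem of Magyar \cite{M1} the set $A$ determines the distance $q\sqrt\lambda$ for every large integer $\lambda$, with $q$ depending only on $d$ and the density. Lyall and Magyar \cite{LM} gave a direct proof, with an optimal count, and extended the result to trees and to pinned configurations. The corresponding statement for the dilates $q\sqrt\lambda\,\Delta$ of a fixed lattice $k$-simplex is due to Magyar \cite{M2} for $d\geq2k+5$, and to Lyall, Magyar, Newman and Woolfitt \cite{LMNW} for $d\geq 2k+3$.

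These proofs add one vertex at a time, and that strategy cannot go much further. A $k$-simplex with edges of length about $R$ is expected to have about $R^{k(d-k-1)}$ lattice copies at the origin, against $R^{(k-1)(d-k)}$ for one of its facets. So when $d<2k$, almost no copy of the facet can be completed.

In this range even the arithmetic problem, with no set $A$ present, is deep. The local-global principle for representations of quadratic forms was proved in bounded codimension by Ellenberg and Venkatesh \cite{EV}, and is now known in codimension three \cite{ELMW}. In codimension two, Kim, Wieser and Yang \cite{KWY} have recently treated $k=2$ under splitting conditions.

\subsection{New results}

A \emph{$k$-simplex} is a set $\Delta=\{0,v_1,\dots,v_k\}$ with the $v_j$ linearly independent. We write $G(\Delta)=(v_i\cdot v_j)$ for its Gram matrix, $D(\Delta)=\det G(\Delta)$, and $\alt(\Delta)$ for its shortest altitude.

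\begin{defn}[Optimal containment and regular simplices]
A set $A\subseteq\Z^d$ \emph{contains $\{0,v_1,\dots,v_k\}$ $\VE$-optimally} if there are $x_1,\dots,x_k\in\Z^d$ with $x_i\cdot x_j=v_i\cdot v_j$ for all $i,j$ and
\[\delta^*\bigl(A\cap(A-x_1)\cap\dots\cap(A-x_k)\bigr)>\delta^*(A)^{k+1}-\VE.\]
A simplex $\Delta$ is \emph{$\theta$-regular} if $\alt(\Delta)\geq D(\Delta)^\theta$ and no square larger than $1/\theta$ divides $D(\Delta)$.
\end{defn}

For $\VE<\delta^*(A)^{k+1}$, optimal containment gives congruent copies inside $A$. Random sets show that the main term $\delta^*(A)^{k+1}$ cannot be increased.

\begin{thm}[Simplices of Codimension Two]\label{two}
Let $k\geq2$, $d\geq k+2$ and $\VE,\theta>0$. For every $A\subseteq\Z^d$ there are a positive integer $q$, bounded in terms of $d,\VE,\theta$, and a threshold $D_0$, such that $A$ contains $q\Delta$ $\VE$-optimally for every $\theta$-regular $k$-simplex $\Delta\subseteq\Z^d$ with $D(\Delta)\geq D_0$.
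\end{thm}

This covers, for example, triangles in $\Z^4$ and tetrahedra in $\Z^5$. The case $d=k+2$ uses the recent theorem \cite{O} (see also \cite{Guo}) that real Dirichlet $L$-functions have no Landau--Siegel zeros. Without that theorem, our proof applies to those $D$ for which the $L$-function of $\Q(\sqrt{-D})$ has no zero in $[1-\theta/\log D,1]$. Nothing else in the paper depends on it.

With two more dimensions no regularity is needed.

\begin{thm}[All Simplices]\label{all}
Let $k\geq1$, $d\geq k+4$ and $\VE>0$. There is a positive integer $q=q(d,\VE)$ with the following property. For every $A\subseteq\Z^d$ there is $h_0$ such that $A$ contains $\VE$-optimally every $k$-simplex $\Delta$ whose squared edge lengths lie in $q\Z$ and which satisfies $\alt(\Delta)\geq h_0$.
\end{thm}

For $k=1$ this is the distance theorem of \cite{M1}. For dilates of one simplex it lowers the dimension from $2k+3$ to $k+4$. The dimension is optimal in both theorems, even if $q$ may depend on $A$.

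\begin{thm}[Sharpness]\label{sharp}\
\begin{itemize}
\item[(i)] If $d=k+1\geq4$, there are $\theta>0$ and $A\subseteq\Z^d$ of positive density such that, for every $q$, the set $A$ contains no congruent copy of $q\Delta$ for some $\theta$-regular $k$-simplices $\Delta\subseteq\Z^d$ of arbitrarily large determinant.
\item[(ii)] If $d\leq k+3$, there is $A\subseteq\Z^d$ of positive density such that, for every $q$, the set $A$ contains no congruent copy of $q\Delta$ for some $k$-simplices $\Delta\subseteq\Z^k$ with $\alt(\Delta)$ arbitrarily large.
\end{itemize}
\end{thm}

Theorems \ref{two} and \ref{all} rest on one principle, whose simplest form is the following. Throughout, $x_1,\dots,x_k$ denote the columns of a $d\times k$ matrix $X$, and $x_0=0$.

\begin{thm}[One Free Coordinate]\label{free}
Let $d\geq4$, $k\geq1$ and $\VE>0$. For every $A\subseteq\Z^d$ there are a positive integer $q$, bounded in terms of $d,k,\VE$, and $N_0$ with the following property. If $N\geq N_0$ and the first rows of a family of matrices in $\Z^{d\times k}$ cover at least $\VE N^k$ points of $[-N,N]^k$, then $A$ contains $\{0,qx_1,\dots,qx_k\}$ $\VE$-optimally for some $X$ in the family.
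\end{thm}

The other $d-1$ rows are completely arbitrary. For this reason we need no equidistribution theorem for the copies of a simplex. Our method gives no explicit bound for $q$, and it does not give the pinned statements of \cite{LM,LMNW}.

\subsection{Outline of paper}

In Section \ref{S2} we reduce Theorems \ref{two}, \ref{all} and \ref{free} to a recurrence statement, Proposition \ref{P1}, and an arithmetic statement, Proposition \ref{P2}.

Section \ref{S3} derives Proposition \ref{P1} from a generalized von Neumann inequality. This uses the degree lowering method of Peluse and Prendiville \cite{PP}, in the ergodic form developed in \cite{F,FK}.

The inequality is proved in Section \ref{S4}, which is the main new step. We average over a special finite family of rational rotations. Two applications of a sampling argument of Katz and Trevisan \cite{KT} isolate a linear parameter in this family. The concatenation theorem of Tao and Ziegler \cite{TZ} then removes all rows but the first.

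Proposition \ref{P2} is proved in Section \ref{S5}, and Theorem \ref{sharp} in Section \ref{S6}.

We write $X\ll Y$ for $X=O(Y)$, and $e(x)=e^{2\pi ix}$. For real $x$, the distance to $\Z$ is $\|x\|$. Random matrices take finitely many values.

\section{Reduction to Matrices with a Generic First Row}\label{S2}

\subsection{Generic sequences}

In codimension two the possible first rows can have density zero. We therefore replace positive density by a bound on Gowers norms.

\begin{defn}[Generic sequences]
Let $\KK=(K_s)_{s\geq2}$. A sequence $(X_\nu)$ of random matrices in $\Z^{d\times k}$ is \emph{$\KK$-generic} if the following holds. The law $\rho_\nu$ of the first row of $X_\nu$ is supported in the set $B_\nu$ of lattice points of a convex body symmetric about $0$, the inradii of these bodies tend to infinity, and for all $s\geq2$
\begin{equation}\label{gen}
\sum_{c,h_1,\dots,h_s\in\Z^k}\ \prod_{\omega\in\{0,1\}^s}\rho_\nu(c+\omega_1h_1+\dots+\omega_sh_s)\leq K_s\,|B_\nu|^{s+1-2^s}.
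\end{equation}
\end{defn}

The sets $B_\nu$ form a F\o lner sequence. If $\rho_\nu\leq C/|B_\nu|$, then \eqref{gen} holds with $K_s=C^{2^s}$.

\begin{propn}[Recurrence along generic sequences]\label{P1}
Given $d\geq4$, $k\geq1$, $\VE>0$ and $\KK$, there is a finite set $\mathcal Q$ of positive integers with the following property. For every $A\subseteq\Z^d$ there is $q\in\mathcal Q$ such that, in every $\KK$-generic sequence, some $X_\nu$ takes a value $X$ for which $A$ contains $\{0,qx_1,\dots,qx_k\}$ $\VE$-optimally.
\end{propn}

\begin{propn}[Generic copies of simplices]\label{P2}
There is a positive integer $q_0=q_0(d)$ with the following property. Let $\Delta_\nu$ be $k$-simplices with integral Gram matrices and $\alt(\Delta_\nu)\to\infty$. Suppose that either
\begin{itemize}
\item[(i)] $d\geq k+4$, or
\item[(ii)] $k\geq2$, $d\in\{k+2,k+3\}$, and each $\Delta_\nu$ is a $\theta$-regular simplex in $\Z^d$.
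\end{itemize}
Then, after finitely many $\nu$ are discarded, there is a $\KK$-generic sequence with $X_\nu^tX_\nu=q_0^2\,G(\Delta_\nu)$. Here $\KK$ depends only on $d$, and in case \textup{(ii)} on $\theta$.
\end{propn}

\subsection{Deduction of Theorems \ref{two}, \ref{all} and \ref{free}}

A sequence of families violating Theorem \ref{free}, with $N\to\infty$, would be a generic sequence violating Proposition \ref{P1}.

For the other two theorems, take $\KK$ from Proposition \ref{P2}, and then take $\mathcal Q$ and $q_1\in\mathcal Q$ from Proposition \ref{P1}. Together the propositions show that any sequence as in Proposition \ref{P2} has a term for which $A$ contains $q_0q_1\Delta_\nu$ $\VE$-optimally. So Theorem \ref{two} holds with $q=q_0q_1$.

Theorem \ref{all} holds with $q=2q_0^2\prod_{q'\in\mathcal Q}q'^2$. Indeed, if $\Delta$ has squared edge lengths in $q\Z$, then $(q_0q_1)^{-1}\Delta$ has an integral Gram matrix.

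\section{Proof of Proposition \ref{P1}}\label{S3}

\subsection{Reduction to a Generalized von Neumann Inequality}

Let $W$ be a finitely generated free abelian group. A \emph{$W$-system} is a measure preserving action $T$ of $W$ on a standard probability space $(\Omega,\mu)$. \emph{Functions on systems are always bounded by $1$ in modulus.}

For $h\in W^s$ let $\Sigma h=h_1+\dots+h_s$. For $\hh=(h^0,h^1)\in W^s\times W^s$ and $\omega\in\{0,1\}^s$ let $h^\omega=(h_1^{\omega_1},\dots,h_s^{\omega_s})$. With $\mathcal C$ denoting complex conjugation, put $\partial_\hh f=\prod_\omega\mathcal C^{|\omega|}T^{\Sigma h^\omega}f$.

\begin{defn}[Box norms]
For finite multisets $B_1,\dots,B_s$ in $W$ let
\[\|f\|_{B_1,\dots,B_s}^{2^s}=\E_{h^0,h^1\in B_1\times\dots\times B_s}\int\partial_\hh f\,d\mu.\]
For subgroups $H_i\leq W$, let $\|f\|_{H_1,\dots,H_s}$ be the infimum of these quantities over $B_i$ in $H_i$. When every $H_i$ equals $W$ we write $\|f\|_{U^s}$.
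\end{defn}

As a function of one $B_i$, the right side is an average of terms $\|\E_{h\in B_i}T^hg\|_2^2$. It therefore decreases when $B_i$ is replaced by a sum $B_i+B'$, and so the infimum is also the limit along any F\o lner sequences.

We use the following standard facts \cite{HK,TZ,FK}. The seminorm decreases when a subgroup is enlarged and increases when a subgroup is appended. For $s\geq2$ and subgroups of finite index,
\begin{equation}\label{index}
\|f\|_{H_1,\dots,H_s}^{2^s}\leq\|f\|_{U^s}^{2^s}\prod_i[W:H_i].
\end{equation}
In an ergodic system, with $\chi$ ranging over eigenfunctions of modulus one,
\begin{equation}\label{erg}
\|f\otimes\bar f\|_{U^s}=\|f\|_{U^{s+1}}^2,\qquad \|f\|_{U^2}^2\leq\sup_\chi\Bigl|\int f\chi\Bigr|.
\end{equation}
Finally, if $h$ ranges over a product set, $|b_i|\leq1$, and $b_i(h)$ does not depend on $h_i$, then
\begin{equation}\label{GCS}
\Bigl|\E_h\,a(h)\prod_{i=1}^sb_i(h)\Bigr|^{2^s}\leq\E_{h^0,h^1}\prod_\omega\mathcal C^{|\omega|}a(h^\omega).
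\end{equation}

On a $\Z^d$-system define the counting function
\[I(X;f_0,\dots,f_k)=\int\prod_{j=0}^kT^{x_j}f_j\,d\mu,\]
and write $\langle\Xi,X\rangle=\operatorname{tr}(\Xi^tX)$.

\begin{propn}[Generalized von Neumann inequality]\label{P3}
Given $d\geq4$, $k,n\geq1$ and $\KK$, there are positive integers $q,r,s,C$ and a random $d\times d$ matrix $M$, with entries in $n!\,\Z$ and with $M^tM=q^2I$, such that the following hold for every $\KK$-generic sequence independent of $M$.
\begin{itemize}
\item[(i)] For all functions $f_0,\dots,f_k$ on an ergodic $\Z^d$-system,
\[\limsup_{\nu\to\infty}|\E\,I(MX_\nu;f_0,\dots,f_k)|\leq1/n+C\min_j\|f_j\|_{U^s}.\]
\item[(ii)] If $\Xi\in\R^{d\times k}$ and $r\,\Xi\notin\Z^{d\times k}$, then $\limsup_\nu|\E\,e(\langle\Xi,MX_\nu\rangle)|\leq1/n$.
\end{itemize}
\end{propn}

We now deduce Proposition \ref{P1}. Write $M_n,q_n$ for the objects above, and suppose that $\mathcal Q=\{q_1,\dots,q_m\}$ fails for every $m$, as witnessed by a set $A_m$.

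By the ergodic form of Furstenberg's correspondence principle (see \cite{BBF}), there are an ergodic $\Z^d$-system $(\Omega_m,\mu_m)$ and an indicator function $\phi^{(m)}$ of mean $\delta^*(A_m)$ such that, for all $X$,
\[I(X;\phi^{(m)},\dots,\phi^{(m)})\leq\delta^*\Bigl(\bigcap_{j=0}^k(A_m-x_j)\Bigr).\]
For each $n\leq m$ take a generic sequence for which $q_n$ fails. Along a subsequence, $\E\,I(M_nX_\nu;f_0,\dots,f_k)$ converges to $\int f_0\otimes\dots\otimes f_k\,d\lambda_{m,n}$ for all $f_j$. Here $\lambda_{m,n}$ is a measure on $\Omega_m^{k+1}$ that has marginals $\mu_m$ and is invariant under the diagonal action.

Fix a nonprincipal ultrafilter. Limits in $m$ are taken along it, and assertions involving $m$ are meant for almost all $m$. Let $\mathcal A$ be the set of sequences $f=(f^{(m)})$ of functions on the $\Omega_m$. Integrals and norms of such sequences are defined as limits in $m$.

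The image of $\mathcal A$ in the ultraproduct $\mathcal H$ of the spaces $L^2(\mu_m)$ is bounded, convex and, by truncation, closed. Hence it is weakly compact. Define
\[\Lambda_n(f_0,\dots,f_k)=\lim_m\int f_0^{(m)}\otimes\dots\otimes f_k^{(m)}\,d\lambda_{m,n}.\]
Then $|\Lambda_n(f_0,\dots,f_k)|\leq\min_j\|f_j\|_2$, and by construction
\begin{equation}\label{contra}
\Lambda_n(\phi,\dots,\phi)\leq\Bigl(\int\phi\Bigr)^{k+1}-\VE\qquad\text{for all }n.
\end{equation}

Let $P_r$ be conditional expectation onto the $r\Z^d$-invariant functions, applied for each $m$. Call $f\in\mathcal A$ \emph{aperiodic} if $\|P_rf\|_2=0$ for every $r\geq1$.

\begin{lem}[Degree lowering]\label{DL}
If one of $f_0,\dots,f_k\in\mathcal A$ is aperiodic, then $\Lambda_n(f_0,\dots,f_k)\to0$ as $n\to\infty$.
\end{lem}

Assume this for the moment. The projections $P_{r!}\phi$ converge in $\mathcal H$ to some $g\in\mathcal A$ with values in $[0,1]$, and $\phi-g$ is aperiodic. Hence $\Lambda_n(\phi,\dots,\phi)-\Lambda_n(g,\dots,g)\to0$. For $n\geq r$ the entries of $M_n$ are divisible by $r!$, so
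\[\Lambda_n(P_{r!}\phi,\dots,P_{r!}\phi)=\int(P_{r!}\phi)^{k+1}\geq\Bigl(\int\phi\Bigr)^{k+1}.\]
Letting $n\to\infty$ and then $r\to\infty$ contradicts \eqref{contra}. This proves Proposition \ref{P1}.

\subsection{Proof of Lemma \ref{DL}}

Call $\chi\in\mathcal A$ a \emph{character} if $T^x\chi^{(m)}=e(\xi^{(m)}\cdot x)\chi^{(m)}$ for some frequencies $\xi^{(m)}\in\R^d/\Z^d$. A character is aperiodic if and only if it is zero in $\mathcal H$ or its frequency is not a fixed rational point. We induct on the number $a$ of the $f_j$ that are not characters.

\emph{Case $a=0$.} The form vanishes unless every $f_j$ is nonzero and the frequencies satisfy $\xi_0+\dots+\xi_k=0$. In that case no fixed $r$ annihilates $(\xi_1,\dots,\xi_k)$, so $|\Lambda_n|\leq1/n$ by Proposition \ref{P3}(ii).

\emph{Case $a=1$.} Let $f_j$ be the exception and let $\xi=\sum_{i\neq j}\xi_i$. By diagonal invariance we may replace $f_j$ by $e(\xi\cdot x)T^xf_j$. Averaging over $x$ turns $f_j$ into a character and does not increase $\|P_rf_j\|_2$. So the previous case applies.

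\emph{Case $a\geq2$.} Choose $j$ so that $f_j$ is not a character and some $f_i$ with $i\neq j$ is aperiodic. Let $\Phi=\bigotimes_{i\neq j}f_i$. Let $\DD_n\in\mathcal A$ be the conditional expectation of $\Phi$ given the $j$th coordinate, with respect to $\lambda_{m,n}$. Thus $\int g\,\DD_n$ is the value of $\Lambda_n$ with $g$ in place of $f_j$.

If the lemma fails, then $\DD_n$ converges weakly along a subsequence to some nonzero $\DD\in\mathcal A$. We restrict $n$ to this subsequence. Since $\int\overline{\DD}\,\DD_n\to\|\DD\|_2^2>0$, Proposition \ref{P3}(i) shows that $\|\DD\|_{U^s}>0$ for some $s$. We claim that, for $s\geq1$,
\begin{equation}\label{lower}
\|\DD\|_{U^{s+2}}>0\quad\Longrightarrow\quad\|\DD\|_{U^{s+1}}>0.
\end{equation}
Granting this, $\|\DD\|_{U^2}>0$, so \eqref{erg} gives a character $\chi$ with $\int\chi\DD\neq0$. Then $\int\chi\DD_n\not\to0$, contrary to the induction hypothesis.

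In the proof of \eqref{lower}, implied constants are independent of $m$ and $n$. For each $m$ choose a cube $Q\subseteq\Z^d$ so large that
\begin{equation}\label{Q}
\E_{\hh\in Q^{2s}}\Bigl|\int\partial_\hh\DD\Bigr|^2\leq\|\DD\|_{U^{s+1}}^{2^{s+1}}+1/m.
\end{equation}
We have $\E_{\hh\in Q^{2s}}\|\partial_\hh\DD\|_{U^2}^4\geq\|\DD\|_{U^{s+2}}^{2^{s+2}}\gg1$. So there are $h^*\in Q^s$, a set $\mathcal E\subseteq Q^s$ of density $\gg1$, and eigenfunctions $\chi_h$ of modulus one and frequency $\xi(h)$, such that
\[\int\chi_h\,\partial_{(h,h^*)}\DD\gg1\qquad(h\in\mathcal E).\]
Put $\chi_h=0$ for $h\notin\mathcal E$. Write $\partial_{(h,h^*)}\DD=T^{\Sigma h}\DD\cdot\prod_ib_{i,h}$, with $b_{i,h}$ independent of $h_i$, and let
\[g=\E_h\,T^{-\Sigma h}\Bigl(\chi_h\prod_ib_{i,h}\Bigr).\]
Then $\int g\,\DD\gg1$, and hence $|\int g\,\DD_n|\gg1$ for large $n$. By diagonal invariance,
\[\int g\,\DD_n=\lim_m\int\E_h\,T^{\Sigma h}\Phi\cdot\chi_h\prod_ib_{i,h}\ d\lambda_{m,n},\]
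where $\chi_h$ and $b_{i,h}$ are functions of the $j$th coordinate. Put $\chi_\hh=\prod_\omega\mathcal C^{|\omega|}\chi_{h^\omega}$. Applying \eqref{GCS} under the integral gives, for large $n$,
\[\E_\hh\,\bigl|\Lambda_n(\partial_\hh f_0,\dots,\chi_\hh,\dots,\partial_\hh f_k)\bigr|\gg1.\]
Here $\chi_\hh$ is in the $j$th place, and the average is with respect to Loeb measure on the ultraproduct of the sets $Q^{2s}$.

At most $a-1$ of these arguments are not characters. By the induction hypothesis and dominated convergence, $\chi_\hh$ fails to be aperiodic for a set of $\hh$ of positive measure. There are countably many rational points, so for one of them, $\zeta$, a proportion $\gg1$ of the $\hh$ have all $h^\omega\in\mathcal E$ and $\sum_\omega(-1)^{|\omega|}\xi(h^\omega)=\zeta$.

Fix a suitable $h^1$. We obtain a set $\mathcal E'\subseteq\mathcal E$ of density $\gg1$ on which $\xi(h)=\xi_1(h)+\dots+\xi_s(h)$, where $\xi_i$ is defined on $Q^s$ and does not depend on $h_i$. By the mean ergodic theorem, the limit along cubes $Y\subseteq\Z^d$
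\[\lim_Y\ \E_{y\in Y}\ e\Bigl(\sum_i\xi_i(h)\cdot y\Bigr)\int\partial_{(h,h^*)}(T^y\DD\cdot\overline\DD)\]
is nonnegative for every $h$, and equals $|\int\chi_h\partial_{(h,h^*)}\DD|^2$ for $h\in\mathcal E'$. Average over $h\in Q^s$ and apply \eqref{GCS} for each $y$. This gives
\[1\ll\lim_Y\E_{y\in Y}\E_\hh\int\partial_\hh(T^y\DD\cdot\overline\DD)=\E_\hh\Bigl|\int\partial_\hh\DD\Bigr|^2.\]
Together with \eqref{Q}, this proves \eqref{lower}.\qed

\section{Proof of Proposition \ref{P3}}\label{S4}

\subsection{Three inequalities}

For a real function $f$ on a $W$-system and a finite set $F\subseteq W$, let
\[m_F(f)=\max_{\emptyset\neq S\subseteq F}\Bigl|\int\prod_{w\in S}T^wf\,d\mu\Bigr|.\]
The first lemma controls an average over an arbitrary large family of patterns by these moments. It adapts the lower bound of Katz and Trevisan \cite{KT} for locally decodable codes. For the link between such codes and recurrence, see \cite{BDG}.

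\begin{lem}[Sampling]\label{samp}
Given $n\geq1$ and $0<\eta<1$, the following holds for all large $J$. Let $p_{l,j}\in W$ for $l\leq J$ and $j\leq n$, and suppose that $p_{1,j},\dots,p_{J,j}$ are distinct for each $j$. Then there are a finite $F\subseteq W$ and a constant $C$ such that, for all real functions $f,f_1,\dots,f_n$ on any $W$-system,
\[\Bigl|\E_{l\leq J}\int f\prod_{j=1}^nT^{p_{l,j}}f_j\,d\mu\Bigr|\leq\eta+C\,m_F(f).\]
\end{lem}

\begin{proof}
Let $F$ be a large box, so that $F^+=\bigcup_{l,j}(F+p_{l,j})$ has at most $2|F|$ points. For an array $b=(b_j(y))_{j\leq n,\,y\in F^+}$ and $y\in F$, put
\[\Phi_b(y)=\E_l\prod_jb_j(y+p_{l,j}).\]

Let $b$ have entries in $[-1,1]$, and let $\tau>0$ be small. Choose independent random variables $\tilde b_j(y)\in\{0,\pm1/\tau\}$ that have mean $b_j(y)$ and are nonzero with probability $\tau$. For fixed $y$, the $J$ products in $\Phi_{\tilde b}(y)$ are independent. So $\Phi_{\tilde b}(y)$ has mean $\Phi_b(y)$ and variance at most $\tau^{-n}/J$. By Markov's inequality, some outcome has at most $6n\tau|F|$ nonzero entries and satisfies
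\[\E_{y\in F}|\Phi_{\tilde b}(y)-\Phi_b(y)|\leq3(\tau^{-n}/J)^{1/2}.\]

Put $\lambda=\eta/4$. Fix $\tau=\tau(n,\eta)$ so small that there are at most $e^{\lambda^2|F|/4}$ such sparse arrays. Then take $J$ so large that the last bound is at most $\eta/2$. Truncating the functions $\Phi_{\tilde b}$ gives a family $\mathcal N$ of at most $e^{\lambda^2|F|/4}$ functions $F\to[-1,1]$ that approximates every $\Phi_b$ in mean to within $\eta/2$. Hence, for every $a:F\to[-1,1]$,
\begin{align*}
\E_{y\in F}\,a(y)\Phi_b(y)&\leq\frac{3\eta}4+\sum_{\varphi\in\mathcal N}\exp\Bigl(\lambda\sum_ya(y)\varphi(y)-\lambda^2|F|\Bigr)\\
&\leq\frac{3\eta}4+e^{-\lambda^2|F|}\sum_{\varphi\in\mathcal N}\prod_{y\in F}\bigl(\cosh\lambda+a(y)\varphi(y)\sinh\lambda\bigr).
\end{align*}
The right side is a fixed multilinear polynomial in the $a(y)$. Its constant term is at most $3\eta/4+e^{-\lambda^2|F|/4}\leq\eta$. Substitute $a(y)=\pm T^yf$ and $b_j(y)=T^yf_j$, and integrate.
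\end{proof}

\begin{lem}[Weighted van der Corput]\label{vdC}
Let $B$ be the set of lattice points of a symmetric convex body in $\R^k$, and let $\rho$ be a probability measure on $B$ satisfying \eqref{gen}. For homomorphisms $w_1,\dots,w_n:\Z^k\to W$ and real $f$,
\[\Bigl|\sum_c\rho(c)\int f\prod_{j=1}^nT^{w_j(c)}f\,d\mu\Bigr|\ll_{n,k,\KK}\|f\otimes f\|_{w_1(B),\dots,w_n(B)}^{1/2}.\]
\end{lem}

\begin{proof}
Replace $c$ by $c+\Sigma h$, translate the integrand by $-\sum_jw_j(h_j)$, and average over $h\in B^n$. The $j$th factor no longer depends on $h_j$, and $c$ ranges over $O(|B|)$ points. By \eqref{GCS} and H\"older's inequality, the $2^n$th power of the left side is
\[\ll|B|^{2^n-1}\,\E_{\hh\in B^{2n}}\Bigl(\sum_c\prod_\omega\rho(c+\Sigma h^\omega)\Bigr)\int\prod_\omega T^{-\sum_jw_j(h_j^{\omega_j})}f\,d\mu.\]
By \eqref{gen} with $s=n+1$, the bracket has mean square at most $K_{n+1}|B|^{2-2^{n+1}}$. The result follows from the Cauchy--Schwarz inequality.
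\end{proof}

\begin{lem}[Concatenation]\label{concat}
Given $W,d,s$ and $\eta>0$, there are $R$, $C$ and $s'\geq2$ with the following property. Let $H_{j,\beta}\leq W$ be subgroups, indexed by $j\leq s$ and by $\beta$ in a finite set $\RR$ with $|\RR|\geq R$. Then on any $W$-system
\[\E_{\beta\in\RR}\|f\|^{1/2}_{H_{1,\beta},\dots,H_{s,\beta}}\leq\eta+C\max\|f\|_{H_1',\dots,H_{s'}'},\]
where each $H_i'$ ranges over the groups $\sum_{\beta\in\RR_0}H_{j,\beta}$ with $j\leq s$, $\RR_0\subseteq\RR$ and $|\RR_0|=d^2$.
\end{lem}

\begin{proof}
We use the Bessel inequality for box norms \cite[Theorem 1.24]{TZ}, with the progressions there exhausting our subgroups. It states that for every $\eta>0$ there is $\delta>0$, depending only on $\eta$, $s$ and the rank of $W$, such that
\[\E_{\beta,\beta'}\|f\|_{(H_{j,\beta}+H_{j',\beta'})_{j,j'\leq s}}\leq\delta\quad\Longrightarrow\quad\E_\beta\|f\|_{(H_{j,\beta})_{j\leq s}}\leq\eta^2.\]
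Iterate this until each group on the left is a sum $H_{j_1,\beta_1}+\dots+H_{j_r,\beta_r}$ with $r\geq sd^2$. If the $\beta_i$ are distinct, each such sum contains one of the groups in the statement. They fail to be distinct with probability at most $r^2/R$, which is less than $\delta/2$ for large $R$. We may then take $C=2/\delta$.
\end{proof}

\subsection{A family of rational rotations}

Identify $\Q^d$ with $\Q(i)\oplus\Q(i)\oplus\Q^{d-4}$, and regard $\Q(i)$ as the first summand. An element $u\in\Q(i)$ of modulus one acts as a rotation, by multiplication on this summand.

By the Green--Tao theorem \cite{GT}, the primes congruent to $1$ modulo $4$ contain arbitrarily long arithmetic progressions. Take such a progression $p_j=p_0+jb$, $|j|\leq N$, with $b>0$, and put $\ell=b/p_0$. For $t=j\ell$ we have $1-t^2=p_jp_{-j}/p_0^2=|\zeta_t|^2$ for some $\zeta_t\in\Q(i)$. Thus
\[g_t(z_1,z_2,y)=(tz_1+\zeta_tz_2,\ -\bar\zeta_tz_1+tz_2,\ y)\]
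is a rational rotation whose upper left $2\times2$ block is $tI$.

The group $SO_d(\Q)$ is dense in the connected analytic manifold $SO_d(\R)$, and the latter spans $\R^{d\times d}$. So there are arbitrarily large subsets of $SO_d(\Q)$ in which any $d^2$ elements are linearly independent. Let $\RR,\RR'$ be two such sets, and let $U,U'$ be finite sets of elements of $\Q(i)$ of modulus one. We take
\[M=q\,\alpha\,u\,g_t\,u'\beta,\]
with $\alpha\in\RR$, $u\in U$, $t\in\{j\ell:|j|\leq N\}$, $u'\in U'$ and $\beta\in\RR'$ independent and uniform.

The parameters are chosen in the order $U,U',\RR',\RR,N,q$. Put $\tau=(2n)^{-4}/4$. The four sets will each have at least $2d^2/\tau$ elements. The integer $q$ is taken so divisible that $M$ has entries in $n!\,\Z$ and all translations below are integral.

\subsection{Proof of Part (i) of Proposition \ref{P3}}

By splitting into real and imaginary parts, it suffices to treat real functions, with $4\eta$ in place of $1/n$ for a given $\eta>0$. Fix the index $j_0$ of the function $f=f_{j_0}$ whose norm is to appear; all choices can be made for the $k+1$ indices at once. Translating by $-x_{j_0}$ and relabelling, we must bound
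\[\mathcal I=\E\int f\prod_{j=1}^kT^{MXa_j}f_j\,d\mu,\]
where $X=X_\nu$ and the $a_j\in\Z^k$ are fixed and nonzero.

For $Y\in\Q^{d\times k}$, let $Z(Y)\in\Q(i)^k$ be its first row plus $i$ times its second row. For a finite $S\subseteq\Q(i)^k$ and a random $Z\in\Q(i)^k$, put
\[[S;Z]=\Bigl|\E\int\prod_{v\in S}T^{q\alpha(v\cdot Z)}f\,d\mu\Bigr|,\qquad v\cdot Z=\sum_jv_jZ_j\in\Q(i)\subseteq\Q^d.\]
Translating $S$ does not change this quantity, so we may always assume $0\in S$. A singleton gives $|\int f|$, which is at most each of the maxima and norms below. We therefore ignore singletons.

Each step is applied to the product of $\Omega$ with the finite probability space of the remaining random parameters.

\emph{Step 1: Removing $u$.} Let $Y=g_tu'\beta X$. Then $uYa_j$ equals $(ua_j)\cdot Z(Y)$ plus a vector independent of $u$. We absorb the translation by that vector into $f_j$. Apply Lemma \ref{samp} to the points $ua_j$, in the subgroup of $\Q(i)^k$ that they generate, with $v$ acting by $T^{q\alpha(v\cdot Z(Y))}$. If $U$ is large, we obtain a finite $F_1\subseteq\Q(i)^k$ and $C_1$ with
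\[|\mathcal I|\leq\eta+C_1\max_{\emptyset\ne S\subseteq F_1}[S;Z(g_tu'\beta X)].\]

\emph{Step 2: Removing $u'$.} We have $Z(g_tu'\beta X)=u'\,tZ(\beta X)+Z'$, where $Z'$ is independent of $u'$. For each $S$, absorb the translations by $q\alpha(v\cdot Z')$ into the functions, and apply Lemma \ref{samp} to the points $u'v$ with $v\in S\setminus\{0\}$. If $U'$ is large, we obtain $F_2$ and $C_2$ with
\[|\mathcal I|\leq2\eta+C_2\max_{\emptyset\ne S\subseteq F_2}[S;tZ(\beta X)].\]
The numbers $\zeta_t$ have now disappeared, and the dependence on $t$ is linear.

\emph{Step 3: Reduction to the first row.} Let $W=\operatorname{Hom}(\Z^{d\times k},\Z^d)$, and let $W_0\leq W$ consist of the maps that depend only on the first row. Put $w_{v,\beta}(X)=r_0\,v\cdot Z(\beta X)$, where the positive integer $r_0$ clears the denominators arising from $F_2$ and $\RR'$.

Fix $S$. We claim that if $\RR'$ is large, then there are $N_0$, $C$ and a finite $F\subseteq W_0$ such that
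\begin{equation}\label{row}
\Bigl|\E_{\beta\in\RR'}\E_{|j|\leq N}\int\prod_{v\in S}T^{jw_{v,\beta}}g\Bigr|\leq\eta/C_2+C\,m_F(g)
\end{equation}
for all $N\geq N_0$ and every real function $g$ on every $W$-system.

Suppose not. Then there are systems and functions $g$, with $N\to\infty$, for which the left side exceeds $\eta/C_2$ while $m_F(g)\to0$ for every finite $F\subseteq W_0$. Pass to a weak limit of the laws of $(T^wg)_{w\in W}$ on $[-1,1]^W$, and let $g_\infty$ be the coordinate at $0$.

Lemma \ref{vdC}, with $\rho$ uniform on $[-N,N]\cap\Z$, bounds the left side of \eqref{row} by box norms of $g\otimes g$ along the progressions $[-N,N]w_{v,\beta}$. Up to $o(1)$, these are at most the box norms along any fixed multisets in the groups $\Z w_{v,\beta}$, and those pass to the limit. Hence
\begin{equation}\label{limit}
\E_{\beta\in\RR'}\|g_\infty\otimes g_\infty\|^{1/2}_{(\Z w_{v,\beta})_{v\in S\setminus\{0\}}}\gg_{|S|}\eta/C_2.
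\end{equation}

Any $d^2$ elements $\beta$ span $\Q^{d\times d}$. In particular they span the matrix units $E_{b1}$, and $E_{b1}X$ depends only on the first row of $X$. So for $v\neq0$, any $d^2$ of the maps $w_{v,\beta}$ generate a group containing a nonzero element of $W_0$.

All box norms of $g_\infty\otimes g_\infty$ along nonzero cyclic subgroups of $W_0$ vanish. Indeed, almost all cubes have distinct vertices, and $m_F(g_\infty)=0$ for $F\subseteq W_0$. By Lemma \ref{concat}, \eqref{limit} is therefore false once $|\RR'|$ is large in terms of $d,k,|S|$ and $\eta/C_2$. This proves \eqref{row}.

Apply \eqref{row} with $w$ acting by $T^{\kappa\alpha w(X)}$, where $\kappa=q\ell/r_0$. Writing $c$ for the first row of $X$, we obtain a finite $F_3\subseteq\operatorname{Hom}(\Z^k,\Z^d)$ and $C_3$, independent of $\RR$, $N$ and $q$, such that for large $N$
\[|\mathcal I|\leq3\eta+C_3\max_{\emptyset\ne S\subseteq F_3}\Bigl|\E_{\alpha\in\RR}\sum_c\rho_\nu(c)\int\prod_{w\in S}T^{\kappa\alpha w(c)}f\,d\mu\Bigr|.\]

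\emph{Step 4: Using the first row.} Translate $S$ so that it contains $0$. By Lemma \ref{vdC}, the upper limit as $\nu\to\infty$ of the last average is
\[\ll_{|S|,k,\KK}\ \E_{\alpha\in\RR}\|f\otimes f\|^{1/2}_{(\kappa\alpha w(\Z^k))_{w\in S\setminus\{0\}}}.\]
For $w\neq0$, any $d^2$ of the groups $\kappa\alpha w(\Z^k)$ generate a subgroup of finite index in $\Z^d$. If $\RR$ is large, then Lemma \ref{concat}, \eqref{index} and \eqref{erg} give $\limsup_\nu|\mathcal I|\leq4\eta+C\|f\|_{U^s}$. Here $s$ and $C$ depend only on the chosen parameters.\qed

\subsection{Proof of Part (ii) of Proposition \ref{P3}}

Fix a value $X$ and put $\Theta=\Xi X^t$, so that $\langle\Xi,MX\rangle=\langle\Theta,M\rangle$. As $d\times d$ matrices,
\[(u_1-u_2)\,g_t\,(u_1'-u_2')=tE,\qquad\text{where }E=(u_1-u_2)(u_1'-u_2').\]
Applying \eqref{GCS} in $u$ and $u'$, and then summing over $t$, gives
\[|\E_M\,e(\langle\Theta,M\rangle)|^4\leq\E_{u_1,u_2,u_1',u_2'}\ \E_{\alpha,\beta}\ \min\Bigl(1,\frac1{N\|q\ell\langle\Theta,\alpha E\beta\rangle\|}\Bigr).\]

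Suppose that $|\E_M\,e(\langle\Theta,M\rangle)|\geq1/(2n)$, so that the left side is at least $4\tau$. Since $E=0$ with probability at most $2\tau$, there is $E\neq0$ such that $\|q\ell\langle\Theta,\alpha E\beta\rangle\|\leq1/(\tau N)$ for a proportion at least $\tau$ of the pairs $(\alpha,\beta)$. Among these pairs, at least $d^2$ values of $\beta$ each occur with at least $d^2$ values of $\alpha$. The corresponding matrices $\alpha E\beta$ therefore span $\Q^{d\times d}$.

Consequently there are positive integers $r_1$ and $C_4$, independent of $N$, $\ell$ and $q$, such that every entry of $q\ell r_1\Theta$ is within $C_4/N$ of an integer.

Put $J=\lfloor N/C_4\rfloor$ and $r=J!\,q\ell r_1$. If $r\,\Xi$ is not integral, then some row $\xi$ of $q\ell r_1\Xi$ has order greater than $J$ modulo $\Z^k$. The first column of $\Theta$ is $\Xi c$, where $c$ is the first row of $X$. So our supposition forces $\|\xi\cdot c\|\leq1/J$.

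Let $\pi_\nu$ be the probability of this event. Taking two independent copies of $c$, and using Cauchy--Schwarz and \eqref{gen} with $s=2$, we find
\[\pi_\nu^4\leq K_2\,|B_\nu|^{-1}\,\bigl|\{x\in B_\nu-B_\nu:\|\xi\cdot x\|\leq2/J\}\bigr|.\]
Along a F\o lner sequence, $\xi\cdot x$ is equidistributed in a closed subgroup of $\R/\Z$ with more than $J$ elements. Hence $\limsup_\nu\pi_\nu^4\ll_kK_2/J$. For large $N$ this gives $\limsup_\nu\pi_\nu\leq1/(2n)$, and the result follows.\qed

\section{Proof of Proposition \ref{P2}}\label{S5}

We use the classical theory of quadratic forms as in \cite{OM}. For $n\leq d$, every integral lattice in the standard space $\Q^n$ lies in a maximal integral lattice. These have determinant dividing $2^n$, so they form finitely many isometry classes. Choose $q_0$ so that each class has a representative inside $q_0^{-1}\Z^n$. Then
\begin{equation}\label{clear}
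\text{if $Y\in\Q^{n\times k}$ and $Y^tY$ is integral, then $q_0^2\,Y^tY=Y_1^tY_1$ for some $Y_1\in\Z^{n\times k}$.}
\end{equation}

We drop the index $\nu$ and write $G$, $D$ and $h=\alt(\Delta)$. Let $L$ be the lattice spanned by $v_1,\dots,v_k$. To $c\in\Z^k$ associate the vector $y$ of the dual lattice $L^*$ with $y\cdot v_j=c_j$. Then $|y|^2=c^tG^{-1}c$. The dual basis vectors have length at most $1/h$, so $|y|\leq1/2$ on the cube
\[\mathcal B=\{c\in\Z^k:\|c\|_\infty\leq h/(2k)\}.\]

\subsection{The case $d\geq k+4$}

For $c\in\mathcal B$ the matrix $G-cc^t$ is positive definite. Since $d-1\geq k+3$, the Hasse--Minkowski theorem shows that it equals $Y^tY$ for some $Y\in\Q^{(d-1)\times k}$. By \eqref{clear} there is an integer matrix $X$ with first row $q_0c$ and $X^tX=q_0^2G$. Choosing $c$ uniformly in $\mathcal B$ gives a generic sequence.

\subsection{The case $d=k+3$}

From now on $L\subseteq\Z^d$, and $P$ is its orthogonal complement in $\Q^d$. Constants may depend on $d$ and $\theta$. Call a prime \emph{large} if it exceeds a suitable $p_0(d,\theta)\geq2q_0+1/\theta$, and \emph{small} otherwise.

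If a large prime $p$ divides $D$, then $p\,\|\,D$. So $L_p=L\otimes\Z_p$ is the orthogonal sum of a unimodular lattice and a line $\langle pu\rangle$, with $u$ a unit. After a change of basis over $\Z_p$,
\begin{equation}\label{local}
|y|^2=Q(c')+\frac{c_k^2}{pu},\qquad c=(c',c_k),
\end{equation}
where $Q$ is unimodular in $k-1$ variables. The generator of the line lies in a hyperbolic plane in $\Z_p^d$ orthogonal to the unimodular part. So $P_p$ is the orthogonal sum of $\langle-pu\rangle$ and a unimodular form.

Now let $d=k+3$. If $P$ represents $1-|y|^2$, then $y$ is the projection of a rational unit vector. A rational isometry takes this vector to the first basis vector, so $G-cc^t$ is the Gram matrix of vectors in $\Q^{d-1}$. As before, it therefore suffices to show that a proportion $\gg1$ of the $c\in\mathcal B$ have $1-|y|^2$ represented by $P_p$ for every $p$.

If $p\nmid2D$, then $P_p$ is isotropic and there is no condition.

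Next consider small primes. The projections $y^{(1)},\dots,y^{(d)}$ of the standard basis vectors lie in $L^*$. The numbers $1-|y^{(a)}|^2$ are represented by $P$ and sum to $3$. So for each small $p$ one of them has valuation at most $1$. Since $v_p(D)$ is bounded, its square class is unchanged when $y^{(a)}$ is altered modulo a suitable bounded power of $p$. Thus one residue class of bounded modulus meets the conditions at all small primes.

Finally let $p\mid D$ be large. If $p\nmid c_k$, then by \eqref{local} the line $\langle-pu\rangle$ represents $1-|y|^2$. If $p\mid c_k$ and $Q(c')\not\equiv1\pmod p$, then $1-|y|^2$ is a unit, and the unimodular plane represents it. Within our residue class, a prime $p\leq\sqrt h$ therefore excludes a proportion $O_k(p^{-2})$. Each of the at most $2/\theta$ prime factors $p>\sqrt h$ of $D$ excludes a proportion $O(h^{-1/2})$. If $p_0$ is large, at least half of the class remains.

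\subsection{The case $d=k+2$}

Put $G'=q_0^2G$, and let $X$ be uniform on the set $\mathcal X$ of all integer solutions of $X^tX=G'$. Its first row lies in the ellipsoid $B=\{c\in\Z^k:|y|\leq q_0\}$, which has inradius $\gg D^\theta$ and satisfies $|B|\asymp\sqrt D$. Let $r(c)$ be the number of $X\in\mathcal X$ with first row $c$. Put $S_c=G'-cc^t$ and
\begin{equation}\label{F}
F(c)=\det S_c=\det G'-c^t\adj(G')\,c=\det G'-c^t\adj(S_c)\,c.
\end{equation}

For large $D$, the polynomial $F$ has no integer zero. Otherwise $|y|=q_0$, and \eqref{local} gives $y\in L_p$ for every large $p$. A bounded multiple of $y$ would then lie in $L$, whose nonzero vectors have length at least $h$.

Let $\psi$ be the quadratic character of $\mathbb K=\Q(\sqrt{-D})$, and put $\mathfrak S=\prod_{p\leq D}(1+\psi(p)/p)$. Define
\[w_p(c)=\begin{cases}1+\bigl(\frac{-\sigma}{p}\bigr)&\text{if $p$ is large and $p\,\|\,F(c)$,}\\ 1+v_p(F(c))&\text{otherwise,}\end{cases}\]
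where $\sigma$ is the determinant of the nondegenerate part of $S_c$ modulo $p$.

\begin{lem}[The number of copies]\label{mass}
We have $|\mathcal X|\gg\sqrt D\,\mathfrak S$.
\end{lem}

\begin{lem}[Copies with a given first row]\label{fibre}
For $c\in B$ we have $r(c)\ll\prod_pw_p(c)$.
\end{lem}

\begin{lem}[Sieve bound]\label{sieve}
For $\mathbf c=(c_0,\dots,c_s)$ put $c_\omega=c_0+\sum_i\omega_i(c_i-c_0)$. Then
\[\E_{\mathbf c\in B^{s+1}}\prod_{\omega\in\{0,1\}^s}\prod_pw_p(c_\omega)\ll_s\mathfrak S^{2^s}.\]
\end{lem}

These three lemmas give \eqref{gen} for $\rho=r/|\mathcal X|$, and so complete the proof of Proposition \ref{P2}. The first uses the class group action familiar from sums of three squares \cite{EMV}. The third follows the method of Erd\H os \cite{E} and Shiu \cite{S}. Khayutin \cite{Kh} combined such a sieve with the absence of exceptional zeros in a related problem.

\begin{proof}[Proof of Lemma \ref{mass}]
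The plane $P$ has discriminant $D$. So it is a line over $\mathbb K$, and its rotations are the multiplications by $z/\bar z$. For a finite idele $z$ of $\mathbb K$, let $\Gamma_z$ be the lattice obtained from $\Z^d$ by applying, at each $p$, the identity on $L$ and $z_p/\bar z_p$ on $P_p$. It is self-dual and contains $L$.

Suppose that $z_p/\bar z_p$ preserves $\Z_p^d$. We claim that $z_p\in\Q_p^\times\mathcal O_p^\times$, where $\mathcal O$ is the ring of integers, unless $p$ is small and ramified. For inert $p$ this is automatic. For split $p$ it holds because the stabilizer is compact.

Let $p\mid D$ be large. The lattice $N=\Z_p^d\cap P_p$ has determinant of valuation one, so it consists of all vectors of integral norm in $P_p$. Hence it is an $\mathcal O_p$-module, with $N^*/N\cong\mathcal O_p/\mathfrak p$. Now $\Z_p^d/(L_p\oplus N)$ is the graph of an isomorphism $L_p^*/L_p\to N^*/N$. So $z_p/\bar z_p\equiv1\pmod{\mathfrak p}$, which forces $z_p$ to have even valuation. This proves the claim.

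It follows that the ideles $z$ for which $\Gamma_z$ lies in a given $O(P)$-orbit belong to $O(1)$ ideal classes. The number of orbits is therefore $\gg h_{\mathbb K}$, the class number.

For each orbit, map $\Gamma_z$ isometrically onto one of our fixed representatives in $q_0^{-1}\Z^d$. Restricting to $L$ and multiplying by $q_0$ gives an element of $\mathcal X$. This element and the representative together determine the orbit. By the class number formula,
\[|\mathcal X|\gg h_{\mathbb K}\gg\sqrt D\,L(1,\psi).\]

By \cite{O}, every real zero $\beta$ of $L(\cdot,\psi)$ satisfies $1-\beta\gg1/\log D$. Hence $L'/L\ll\log D$ on $[1,2]$, by \cite[Theorem 11.4]{MV}. Therefore $L(1,\psi)\asymp L(1+1/\log D,\psi)\asymp\mathfrak S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fibre}]
Let $S$ be the lattice with Gram matrix $S_c$, and let $V=\Q S\perp\langle F(c)\rangle$. The number $r(c)$ counts isometric embeddings $S\to\Z^{k+1}$. Each extends to an isometry $V\to\Q^{k+1}$. The preimage $\Gamma$ of $\Z^{k+1}$ determines the embedding up to $O(1)$ choices. So $r(c)\ll\prod_pn_p$, where $n_p$ counts the self-dual lattices $\Gamma_p\supseteq S_p$ in $V_p$.

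Write $v=v_p(F(c))$. By \eqref{F}, the greatest common divisor of the entries of $\adj(S_c)$ divides $\det G'$.

We shall use the following fact about a plane over $\Q_p$, in which maximal means maximal among lattices with integral norms. A vector whose norm has valuation $j\geq0$ lies in exactly $j+1$ maximal lattices if the plane is hyperbolic, and in exactly one otherwise.

\emph{Large $p$, with $S_c$ of corank at most one modulo $p$.} Write $S_p=S_1\perp\langle b\rangle$, with $S_1$ unimodular and $v_p(b)=v$. Then $\Gamma_p=S_1\perp N$, where $N$ is self-dual in the plane $\langle b,\,b\det S_1\rangle$ and contains a given vector of norm $b$. So $n_p\leq v+1$. If $v=1$ and $-\det S_1$ is not a square, the plane has no self-dual lattice. Hence $n_p\leq w_p(c)$.

\emph{Other large $p$.} Here $p\mid D$ and $v\geq2$, and $S_p=S_1\perp\langle b_1,b_2\rangle$ with $S_1$ unimodular and $v_p(b_1)=1$. We count self-dual ternary lattices $N$ containing a given vector $x$ of norm $b_1$. The lattice $N\cap x^\perp$ has determinant of valuation one, so it is the unique maximal lattice of an anisotropic plane. Then $N$ corresponds to an isotropic line in the discriminant group of $\Z_px\perp(N\cap x^\perp)$, which is a nondegenerate plane over $\mathbb F_p$. So $n_p\leq2\leq w_p(c)$.

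\emph{Small $p$.} For primitive $a$, the determinant of $S_c$ on the kernel of $a$ is $a^t\adj(S_c)a$. So $S_p$ has a primitive sublattice $S_1$ of rank $k-1$ with $v_p(\det S_1)\leq v_p(2\det G')\ll1$.

The binary lattice $N=\Gamma_p\cap S_1^\perp$ has determinant dividing $\det S_1$. It therefore has bounded index in a maximal lattice, and it determines $\Gamma_p$ up to $O(1)$ choices. It also contains the generator of $S_p\cap S_1^\perp$, whose norm has valuation $v+O(1)$. Hence $n_p\ll v+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sieve}]
Constants may now depend on $s$, and we may assume that $D$ is large. Put $m=2^s$, $n=\prod_\omega F(c_\omega)$ and $\Psi_p=\prod_\omega w_p(c_\omega)$. Then
\[0<|n|\leq D^{O(1)},\qquad\Psi_p\leq\min\bigl(2^{v_p(n)},(1+v_p(n))^m\bigr).\]
The event $p^v\,\|\,n$, and the value of $\Psi_p$ on it, depend only on $\mathbf c$ modulo $p^{v+1}$.

\emph{Local estimates.} Let $\PP$ be Haar measure over $\Z_p$. Let $g$ be the multiplicative function with $g(p^v)=\int\Psi_p1_{p^v\|n}\,d\PP$. We claim that
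\begin{equation}\label{dens}
\begin{gathered}
\PP(p\mid n)=\frac mp+O(p^{-2}),\qquad g(p)=\frac{m(1+\psi(p))}p+O(p^{-2}),\\
\PP(p^v\mid n)\ll p^{-\max(2,\,v/(2m))}\qquad(v\geq2).
\end{gathered}
\end{equation}
Any two of the $c_\omega$ are independent and uniform. So it suffices to prove the same estimates for a single $c$, with $m=1$ and $n=F(c)$.

On lines in a suitable direction, $F$ is a quadratic polynomial whose leading coefficient is a unit for large $p$, and has bounded valuation for small $p$. Hence $\PP(p^v\mid F)\ll p^{-v/2}$. For small $p$ nothing more is needed.

For large $p\nmid D$, the quadric $F=0$ is smooth modulo $p$. Since $k\geq2$, it has $p^{k-1}(1+O(1/p))$ points. At each of them $\adj(S_c)$ has rank one, and its nonzero values lie in the square class of $\sigma$. By \eqref{F} this is the class of $D$, so $w_p=1+\psi(p)$ when $p\,\|\,F$.

For large $p\mid D$, \eqref{local} shows that $F$ is a unit times $pu(q_0^2-Q(c'))-c_k^2$. So $p\mid F$ exactly when $p\mid c_k$, and then $p\,\|\,F$ unless $Q(c')\equiv q_0^2$. Also $\sigma$ is a fixed unit times $q_0^2-Q(c')$, whose Legendre symbol has mean $O(1/p)$. Since $\psi(p)=0$, this proves \eqref{dens}.

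\emph{Large prime powers.} Let $z=D^{\theta/20}$. Every residue class of modulus at most $z^4$ contains its expected share of $B^{s+1}$, up to a factor $1+O(z^{-16})$.

Fix a large constant $p_1$, to be specified below, and put $\gamma=1/(2p_1)$. Discard $\mathbf c$ if $p^v\mid n$ for some $p\leq z^{1/2}$ and $v\geq2$ with $p^v\geq z^\gamma$. The least such $v$ has $p^v\leq z$. By \eqref{dens}, we discard a proportion
\[\ll\sum_p\min(p^{-2},z^{-\gamma/(2m)})\ll z^{-\gamma/(4m)}.\]
Since $\prod_p\Psi_p\leq D^{o(1)}$ and $\mathfrak S\gg1/\log D$, these $\mathbf c$ contribute negligibly.

\emph{The main range.} For each remaining $\mathbf c$, let $p^*\leq\infty$ be the largest prime for which
\[a=\prod_{p<p^*}p^{v_p(n)}\leq z.\]
Let $j\geq1$ be least with $p^*>z^{1/(j+1)}$. All prime factors of $a$ are at most $z^{1/j}$. The quotient $n/a$ has $O(j)$ prime factors, so $\prod_{p\nmid a}\Psi_p\leq e^{Cj}$, with $C$ independent of $p_1$. If $j\geq2$, then our discarding ensures that $a>z^{1/2}$, and hence also that $z^{1/j}\geq p^*\geq p_1$.

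Fix $j$, $a$ and the class of $\mathbf c$ modulo $a^2$. We require that $p\nmid n$ for all $p\leq z^{1/(j+1)}$ not dividing $a$. By Selberg's upper bound sieve of level $z^2$ and \eqref{dens}, this holds for a proportion $\ll(j/\log z)^m(a/\varphi(a))^m$ of the class.

Put $\delta=(2C+2)j/\log z$, and choose $p_1$ so large that $\delta\leq1/(100m)$ for every $j$ that occurs. Then $1\ll a^\delta e^{-(C+1)j}$. So the contribution of a given $j$ is
\[\ll e^{-j}\Bigl(\frac j{\log z}\Bigr)^m\prod_{p\leq z^{1/j}}\Bigl(1+\Bigl(\frac p{p-1}\Bigr)^m\sum_{v\geq1}g(p^v)p^{v\delta}\Bigr).\]
By \eqref{dens}, the terms with $v\geq2$ sum to $O(p^{-3/2})$, and $\sum_{p\leq z^{1/j}}g(p)(p^\delta-1)\ll1$. The product is therefore $\ll\prod_{p\leq z}(1+g(p))\ll(\mathfrak S\log z)^m$. Summing over $j$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{S6}

For real $\alpha$, the Bohr set $A_\alpha=\{x\in\Z^d:\dist(\alpha x,\Z^d)<1/10\}$ has positive density. No difference $x$ of two of its points has $\alpha x$ congruent modulo $\Z^d$ to a vector with length in $(1/5,1/2)$.

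\subsection{Proof of Part (i)}

There are $\gg R^d/\log R$ vectors $n\in\Z^d$ with $R/2\leq|n|\leq R$ and $D=|n|^2$ prime. Only $O(R^{d-1/2})$ of them are orthogonal to a nonzero integer vector of length at most $R^{1/(2d)}$. Choose one that is not. Then $L=\Z^d\cap n^\perp$ has determinant $D$, and a reduced basis $b_1,\dots,b_k$ spans a simplex with altitudes $\gg R^{1/(2d)}$.

Choose a primitive $a\in[1,\log R]^k$ such that $v_1=\sum a_jb_j$ satisfies $|v\cdot v_1|\geq\log\log R$ for all nonzero $v\in\Z^d$ with $|v|\leq\log\log R$. This is possible because each $v$ excludes a proportion $O(\log\log R/\log R)$ of the $a$. Complete $a$ to a unimodular matrix with entries $O(\log R)$. The resulting basis $v_1,\dots,v_k$ of $L$ spans a $\theta$-regular simplex $\Delta$, with $\theta=1/(5d)$.

Let $R\to\infty$ along a sequence so sparse that, for each nonzero $v\in\Z^d$, the integers $v\cdot v_1$ are eventually distinct. By Weyl's metric theorem there is $\alpha$ such that the points $\alpha q^{1-k}v_1$ are equidistributed modulo $\Z^d$ for every $q$.

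Fix $q$ and let $D>2q$. By Witt's theorem, any lattice copy of $q\Delta$ is a translate of $q\gamma\Delta$ with $\gamma\in O_d(\Q)$. The self-dual lattice $\Gamma=\gamma^{-1}\Z^d$ contains $qL$. Its intersections with $\Q L$ and $\Q n$ have equal determinants, so it contains $q^kn$. Thus $\Gamma_p\supseteq q^k\Z_p^d$ for $p\neq D$.

At $p=D$ there are two self-dual lattices containing $L\oplus\Z n$, and the reflection in $\Q L$ exchanges them. After composing $\gamma$ with this reflection if necessary, $q^k\gamma$ is therefore an integer matrix.

Infinitely often $\alpha q^{1-k}v_1$ is congruent to a vector $y$ with $q^k|y|\in(1/5,1/2)$. Then $\alpha q\gamma v_1\equiv q^k\gamma y$ for every such $\gamma$, so $A_\alpha$ contains no copy of $q\Delta$.\qed

\subsection{Proof of Part (ii)}

Choose $\alpha$ so that the sequence $2^j\alpha$ is dense modulo $1$. Let $n$ be any positive multiple of $q$. Let $q\Delta$ have orthogonal edges of lengths $n,\dots,n,2^jn$ at the origin, and let $\{0,x_1,\dots,x_k\}\subseteq\Z^d\subseteq\Z^{k+3}$ be a copy of it.

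There are finitely many possibilities for $x_1,\dots,x_{k-1}$. By Witt's theorem, their orthogonal complement in $\Q^{k+3}$ is isometric to the sum of four squares, which is anisotropic over $\Q_2$. So the norms of its primitive integer vectors have bounded $2$-adic valuation.

Hence there is $b$, independent of $j$, such that $x_k=2^{j-b}y$ with $y$ integral and $|y|=2^bn$. For infinitely many $j$ we have $2^bn\,\|2^{j-b}\alpha\|\in(1/5,1/2)$, and then $A_\alpha$ contains no copy of $q\Delta$. Since $\alt(q\Delta)\geq n/\sqrt k$ and $n$ is arbitrary, the proof is complete.\qed

\begin{thebibliography}{99}

\bibitem{BBF} {\sc M. Beiglb\"ock, V. Bergelson and A. Fish}, {\em Sumset phenomenon in countable amenable groups}, Adv. Math. 223 (2010).

\bibitem{B} {\sc J. Bourgain}, {\em A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. 54 (1986).

\bibitem{BDG} {\sc J. Bri\"et, Z. Dvir and S. Gopi}, {\em Outlaw distributions and locally decodable codes}, Theory Comput. 15 (2019).

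\bibitem{ELMW} {\sc M. Einsiedler, E. Lindenstrauss, A. Mohammadi and A. Wieser}, {\em Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, preprint, 2025.

\bibitem{EMV} {\sc J. Ellenberg, P. Michel and A. Venkatesh}, {\em Linnik's ergodic method and the distribution of integer points on spheres}, in Automorphic Representations and $L$-functions, Tata Inst. Fund. Res., 2013.

\bibitem{EV} {\sc J. Ellenberg and A. Venkatesh}, {\em Local-global principles for representations of quadratic forms}, Invent. Math. 171 (2008).

\bibitem{E} {\sc P. Erd\H os}, {\em On the sum $\sum_{k=1}^xd(f(k))$}, J. London Math. Soc. 27 (1952).

\bibitem{F} {\sc N. Frantzikinakis}, {\em Joint ergodicity of sequences}, Adv. Math. 417 (2023).

\bibitem{FK} {\sc N. Frantzikinakis and B. Kuca}, {\em Joint ergodicity for commuting transformations and applications to multiple recurrence}, Invent. Math. 239 (2025).

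\bibitem{FKW} {\sc H. Furstenberg, Y. Katznelson and B. Weiss}, {\em Ergodic theory and configurations in sets of positive density}, in Mathematics of Ramsey Theory, Springer, 1990.

\bibitem{GT} {\sc B. Green and T. Tao}, {\em The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008).

\bibitem{Guo} {\sc V. Z. Guo}, {\em An explicit elementary proof of no Landau--Siegel zeros}, arXiv:2610.30476.

\bibitem{HK} {\sc B. Host and B. Kra}, {\em Nilpotent Structures in Ergodic Theory}, Amer. Math. Soc., 2018.

\bibitem{KT} {\sc J. Katz and L. Trevisan}, {\em On the efficiency of local decoding procedures for error-correcting codes}, Proc. 32nd ACM STOC, 2000.

\bibitem{Kh} {\sc I. Khayutin}, {\em Joint equidistribution of CM points}, Ann. of Math. 189 (2019).

\bibitem{KWY} {\sc W. Kim, A. Wieser and P. Yang}, {\em Representations of binary quadratic forms by quaternary quadratic forms}, arXiv:2604.19437.

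\bibitem{LM} {\sc N. Lyall and \'A. Magyar}, {\em Distances and trees in dense subsets of $\Z^d$}, arXiv:1509.09298.

\bibitem{LMNW} {\sc N. Lyall, \'A. Magyar, A. Newman and P. Woolfitt}, {\em Discrete maximal operators and pinned simplices}, arXiv:2301.11359.

\bibitem{M1} {\sc \'A. Magyar}, {\em On distance sets of large sets of integer points}, Israel J. Math. 164 (2008).

\bibitem{M2} {\sc \'A. Magyar}, {\em $k$-point configurations in sets of positive density of $\Z^n$}, Duke Math. J. 146 (2009).

\bibitem{MV} {\sc H. L. Montgomery and R. C. Vaughan}, {\em Multiplicative Number Theory I}, Cambridge Univ. Press, 2007.

\bibitem{OM} {\sc O. T. O'Meara}, {\em Introduction to Quadratic Forms}, Springer, 1963.

\bibitem{O} {\sc OpenAI}, {\em Uniform exclusion of Landau--Siegel zeros}, preprint, 2026, github.com/openai/math.

\bibitem{PP} {\sc S. Peluse and S. Prendiville}, {\em Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

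\bibitem{S} {\sc P. Shiu}, {\em A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).

\bibitem{TZ} {\sc T. Tao and T. Ziegler}, {\em Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016, Paper No. 13.

\end{thebibliography}
\end{document}
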